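\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\Fla}{\Fl^{a}}
\newcommand{\cta}{\Conf_3(\widetilde{\Fl})}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
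\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\renewcommand{\thesubsection}{\arabic{section}.\alph{subsection}}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\begin{document}

\title{Graded Littlewood-Richardson coefficients via colliding flags}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Magee parametrized a basis of $\OO(\cta)$, the ring of functions on configurations of three decorated flags, by the integral points of a cone. The slices of this cone count Littlewood-Richardson coefficients. I refine the count by the order of vanishing along the locus where two of the flags coincide. For $\SL_n$ and $\Sp_{2n}$, this order is given by a concave integral piecewise linear function on the cone. The result is a lattice point formula for the graded multiplicities of the Feigin-Loktev fusion product $V_\lambda * V_\mu$. From it I deduce the conjectured defining relations of $V_\lambda * V_\mu$ for these groups, in every rank and for all weights, and a graded form of the Schur positivity conjecture. For $\SL_n$ I also express the graded character as a sum over the intersection of two explicit polytopes.
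\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Summary of results}

In this paper I obtain polytopes that compute a $q$-analogue of the Littlewood-Richardson coefficients. Let $G$ be $\SL_n$ or $\Sp_{2n}$ over $\C$, with Borel subgroup $B=HU$. Write $\Fl=G/B$, $\widetilde{\Fl}=G/U$ and $\cta=G\backslash\widetilde{\Fl}^{\times 3}$. Then
\[
\OO(\cta)=\bigoplus_{\lambda,\mu,\nu}\Hom_G(V_\lambda\otimes V_\mu,V_\nu).
\]
In type $A$, Magee \cite{Magee} showed that this ring has a basis of theta functions, indexed by the integral points of a cone cut out by a Landau-Ginzburg potential. The dimensions $c^\nu_{\lambda\mu}$ of the summands therefore count integral points of polytopes.

Each summand carries a filtration. Let $\ord F$ be the order of vanishing of $F$ along the locus where the first two underlying flags are equal, and set
\[
c^\nu_{\lambda\mu}(q)=\sum_{k\geq 0}q^k\dim\frac{\{F\in\Hom_G(V_\lambda\otimes V_\mu,V_\nu):\ord F\geq k\}}{\{F\in\Hom_G(V_\lambda\otimes V_\mu,V_\nu):\ord F> k\}}.
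\]
This is the graded multiplicity of $V_\nu$ in the \emph{fusion product} $V_\lambda*V_\mu$ of Feigin and Loktev \cite{FL}, and $c^\nu_{\lambda\mu}(1)=c^\nu_{\lambda\mu}$.

The theta basis of \cite{Magee} is not adapted to the filtration. For three adjoint representations of $\SL_3$ it consists of $\tr(xyz)$ and $\tr(yxz)$. Both have order $1$, and their sum has order $2$. The first result is that the lattice point count can be refined nevertheless.

\begin{theorem}\label{thm:cone}
There are a rational polyhedral cone $\Xi$, a linear map $p\mapsto(\lambda,\mu,\nu)$ with fibers $\Xi^\nu_{\lambda\mu}\subset\Xi$, and a function $d:\Xi\to\R$, with the following properties.
\begin{enumerate}
\item $d$ is the minimum of finitely many integral linear forms.
\item $\OO(\cta)$ has a basis $\{F_p\}_{p\in\Xi(\Z)}$ in which $\Xi^\nu_{\lambda\mu}(\Z)$ indexes a basis of $\Hom_G(V_\lambda\otimes V_\mu,V_\nu)$.
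\item $\ord\big(\sum_p a_pF_p\big)=\min\{d(p):a_p\neq0\}$.
\end{enumerate}
In particular,
\[
c^\nu_{\lambda\mu}(q)=\sum_{p\in\Xi^\nu_{\lambda\mu}(\Z)}q^{d(p)}.
\]
Moreover, the Rees algebra of the filtration degenerates flatly to the semigroup algebra of $\{(p,k)\in\Xi(\Z)\times\Z:k\leq d(p)\}$.
\end{theorem}

Here $\Xi$ is the Berenstein-Zelevinsky cone \cite{BZ} in string coordinates, for a particular reduced word given in Section~\ref{subsec:word}.

The degeneration controls the singularities of the Rees algebra, and this turns out to determine the fusion product completely. Write $\lambda_\alpha=\langle\lambda,\alpha^\vee\rangle$. Let $\Phi_0$ be the set of positive roots $\alpha$ with $\omega_\alpha\leq1$ for every fundamental weight $\omega$. For $\SL_n$ it contains every positive root. For $\Sp_{2n}$ it consists of the $\varepsilon_i-\varepsilon_j$ and the $2\varepsilon_i$.

\begin{theorem}\label{thm:relations}
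For all dominant $\lambda$ and $\mu$, the fusion product $V_\lambda*V_\mu$ is the $\g[t]$-module generated by a vector $v$ subject to the relations of a highest weight vector of the $\g$-module $V_{\lambda+\mu}$ and the relations
\[
(\fb\otimes t)v=0,\qquad(\g\otimes t^2\C[t])v=0,\qquad (f_\alpha\otimes t)^{\min(\lambda_\alpha,\mu_\alpha)+1}v=0\quad(\alpha>0).
\]
It is enough to impose the last relation for $\alpha\in\Phi_0$.
\end{theorem}

Comparing two such presentations gives the following at once.

\begin{cor}\label{cor:positivity}
Suppose $\lambda+\mu=\lambda'+\mu'$ and $\min(\lambda_\alpha,\mu_\alpha)\leq\min(\lambda'_\alpha,\mu'_\alpha)$ for all $\alpha\in\Phi_0$. Then $V_\lambda*V_\mu$ is a graded quotient of $V_{\lambda'}*V_{\mu'}$. Hence $c^\nu_{\lambda'\mu'}(q)-c^\nu_{\lambda\mu}(q)$ has non-negative coefficients for every $\nu$.
\end{cor}

For $\SL_n$ there is also a closed formula. Write $(i,j)$ for the root $\varepsilon_i-\varepsilon_j$, $i<j$, and order these pairs componentwise. For $m\in\Z_{\geq0}^{\Phi^+}$, let $L_{(i,j)}(m)$ be the largest sum of entries of $m$ along a chain of pairs $(k,l)$ with $i\leq k<l\leq j$. The integral points of the Feigin-Fourier-Littelmann-Vinberg polytope form the set
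\[
P(\lambda)=\{m\in\Z_{\geq0}^{\Phi^+}:L_\alpha(m)\leq\lambda_\alpha\text{ for all }\alpha>0\}.
\]
Put $|m|=\sum m_\alpha$ and $\wt m=\sum m_\alpha\alpha$. For any weight $\nu$, define $\chi_\nu$ by the Weyl character formula, so that $\chi_\nu$ is zero or $\pm$ an irreducible character.

\begin{theorem}\label{thm:formula}
For $G=\SL_n$ and all dominant $\lambda$ and $\mu$,
\[
\sum_\nu c^\nu_{\lambda\mu}(q)\,\chi_\nu=\sum_{m\in P(\lambda)\cap P(\mu)}q^{|m|}\,\chi_{\lambda+\mu-\wt m}.
\]
\end{theorem}

For example, take $\SL_3$ and $\lambda=\mu=\rho$. Two of the eight terms vanish, and what remains is $\chi_{2\rho}+q(\chi_{3\omega_1}+\chi_{3\omega_2}+\chi_\rho)+q^2(\chi_\rho+\chi_0)$.

These results have limits. The basis in Theorem~\ref{thm:cone} involves choices, and I do not list the linear forms defining $d$. The formula of Theorem~\ref{thm:formula} is explicit, but it can involve cancellation. I prove nothing outside types $A$ and $C$.

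\subsection{Earlier work}

The ungraded theory of \cite{Magee} has been carried over to other groups. Fei \cite{FeiTensor} gave cluster theoretic polyhedral models in simply laced type. Francone \cite{Francone} showed that $\OO(\cta)$ is an upper cluster algebra in every type. Cheung, Magee, Mandel and Muller \cite{CMMM} removed the need for optimized seeds in Magee's method. More recently, Fei \cite{FeiBlocks} constructed a second theta basis in type $A$, adapted to the filtration by conformal blocks. That filtration is different from the one studied here.

The filtration by vanishing along the diagonal underlies Wahl's Gaussian maps, whose first step was studied by Kumar \cite{Kumar}. The presentation in Theorem~\ref{thm:relations} is a conjecture usually attributed to E.~Feigin. Fourier \cite{Fourier} studied it for $\mathfrak{sl}_n$ and verified it for special families of weights. Barth and Kus \cite{BK} treated Lie algebras of rank two, where they also gave lattice point formulas for $c^\nu_{\lambda\mu}(q)$. To my knowledge, neither the presentation nor a lattice point formula was known for all weights in higher rank.

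At $q=1$, Corollary~\ref{cor:positivity} contains the Schur positivity conjecture of \cite{DP,CFS} in types $A$ and $C$. That the presentation would imply this conjecture was the motivation of \cite{Fourier}. The ungraded statement in type $A$ was recently proved by Speyer \cite{Speyer} by a different method.

\subsection{The diagonal as a boundary divisor}

In \cite{Magee}, inequalities come from divisors along which the cluster volume form has a pole. We would like the blow-up of the diagonal to give one more such divisor. This requires an anticanonical section vanishing to order $N=\dim\Fl$ along the diagonal, and the product of the frozen variables does not vanish that much once the rank exceeds $1$.

In Section~\ref{sec:cone} I use a different section that does, and I show that for a suitable reduced word the two sections have the same leading term. A convexity argument then gives Theorem~\ref{thm:cone}. In type $A$ the new section is, up to conventions, the product of the frozen sections of \cite{FeiBlocks}. Sections with this maximal vanishing also occur in the Frobenius splitting approach to Wahl's conjecture \cite{LMP,LT,Thomsen}. The idea of playing a Frobenius trace against leading terms appears in \cite{Knutson}.

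In Section~\ref{sec:relations} I use the rational singularities supplied by Theorem~\ref{thm:cone} to identify the invariant divisors of the special fiber of the Rees family. They come from roots, which gives Theorem~\ref{thm:relations}. Section~\ref{sec:formula} proves Theorem~\ref{thm:formula}.

\section{Discussion of the filtration}
\subsection{Representation theory background}\label{subsec:RT}

Let $r$ be the rank of $G$, and let $V$ be its standard representation, of dimension $\ell=n$ or $2n$. Write $e_\alpha,f_\alpha$ for root vectors, $e_1,\dots,e_r$ for the simple ones, and $v_\lambda\in V_\lambda$ for a highest weight vector. We identify $\g/\fb$ with $\fn^-$ when convenient.

View $\varphi\in(V_\lambda\otimes V_\mu)^*$ as the function $\varphi(g_1,g_2)=\langle\varphi,g_1v_\lambda\otimes g_2v_\mu\rangle$ on $\widetilde{\Fl}\times\widetilde{\Fl}$. If $\varphi$ vanishes to order exactly $k$ over the diagonal of $\Fl\times\Fl$, then
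\[
\varphi(g\exp(\tau x),g)=\tau^k\,\overline\varphi(g,x)+O(\tau^{k+1}).
\]
The \emph{initial form} $f=\overline\varphi$ is a non-zero function on $G\times\g/\fb$. It is homogeneous of degree $k$ in $x$, and it satisfies
\begin{equation}\label{eq:equivariance}
f(gb,\Ad_b^{-1}x)=(\lambda+\mu)(b)\,f(g,x)\qquad(b\in B).
\end{equation}
Let $\cG_{\lambda,\mu}$ be the span of these initial forms. The associated graded ring of $\OO(\widetilde{\Fl}\times\widetilde{\Fl})$ is the domain $\cG=\bigoplus_{\lambda,\mu}\cG_{\lambda,\mu}$.

Next, let $\g[t]$ act on $V_\lambda\otimes V_\mu$ by evaluation at $t=1$ in the first factor and at $t=0$ in the second. The degree in $t$ filters this module, starting from the cyclic vector $v_\lambda\otimes v_\mu$. By definition, $V_\lambda*V_\mu$ is the associated graded module. The $k$th filtered piece is spanned by the vectors $g(x^jv_\lambda\otimes v_\mu)$ with $g\in G$, $x\in\g$ and $j\leq k$. Its annihilator is therefore $\{\ord>k\}$, and so
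\[
(V_\lambda*V_\mu)^*=\cG_{\lambda,\mu}.
\]

For a polynomial $f$ on $\g/\fb$ and a positive root $\alpha$, let $\deg_\alpha f$ be the degree in $y$ of $f(x+y\Ad_bf_\alpha)$, for generic $x$ and generic $b\in B$. For a function satisfying \eqref{eq:equivariance}, apply this definition to $f(g,\cdot)$ for generic $g$. In both cases $-\deg_\alpha$ is a valuation. Set
\[
\cM_{\lambda,\mu}=\{f\in\OO(G\times\g/\fb)\text{ satisfying \eqref{eq:equivariance}}:\ \deg_\alpha f\leq\min(\lambda_\alpha,\mu_\alpha)\text{ for all }\alpha\in\Phi_0\}.
\]

\begin{lemma}\label{lem:reduction}
We have $\cG_{\lambda,\mu}\subset\cM_{\lambda,\mu}$, and Theorem~\ref{thm:relations} follows if these spaces are equal.
\end{lemma}

\begin{proof}
The relations of Theorem~\ref{thm:relations} hold in $V_\lambda*V_\mu$. For the last one, note that $v_\lambda\otimes v_\mu$ is killed by both $(f_\alpha\otimes t)^{\lambda_\alpha+1}$ and $(f_\alpha\otimes(t-1))^{\mu_\alpha+1}$.

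Let $K$ be the graded module defined by the relations, the last being imposed only for $\alpha\in\Phi_0$. Then $K$ surjects onto $V_\lambda*V_\mu$. The subspace $\g\otimes t$ acts on $K$ by commuting operators. So the degree $k$ part of $K$ is a finite dimensional $G$-module, spanned by the vectors $g(x\otimes t)^kv$. Pairing with $g\exp(x\otimes t)v$ therefore embeds the graded dual $K^*$ in $\OO(G\times\g/\fb)$. The relations put the image in $\cM_{\lambda,\mu}$. The resulting inclusions $\cG_{\lambda,\mu}\subset K^*\subset\cM_{\lambda,\mu}$ prove both claims.
\end{proof}

We will need a supply of initial forms. Let $V^{(a)}\subset V$ be the $B$-stable subspace of dimension $a$. For $1\leq a\leq b\leq r$, an element $x\in\g/\fb$ induces a linear map $x_{a,b}:V^{(a)}\to V/V^{(b)}$. Its minors always include the empty minor $1$.

\begin{lemma}\label{lem:minors}
\begin{enumerate}
\item Every minor of $x_{a,b}$ is $f(1,x)$ for some $f\in\cG_{\omega_a,\omega_b}$, and also for some $f\in\cG_{\omega_b,\omega_a}$.
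\item For $\alpha\in\Phi_0$, some $f\in\cG_{\lambda,\mu}$ has $\deg_\alpha f=\min(\lambda_\alpha,\mu_\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the equivariant map $\bigwedge^aV\otimes\bigwedge^bV\to\bigwedge^{a-k}V\otimes\bigwedge^{b+k}V$ that transfers $k$ factors from left to right. Write $v_{\omega_a}=p_1\wedge\dots\wedge p_a$. The image of $\exp(\tau x)v_{\omega_a}\otimes v_{\omega_b}$ is
\[
\tau^k\sum_{|J|=k}\pm\Big(\bigwedge_{j\notin J}p_j\Big)\otimes\Big(\bigwedge_{j\in J}xp_j\wedge v_{\omega_b}\Big)+O(\tau^{k+1}).
\]
So the coordinates of this map vanish to order at least $k$ along the diagonal. At $g=1$ their $\tau^k$ terms give all $k\times k$ minors of $x_{a,b}$. Exchanging the two factors replaces $x$ by $-x$. This proves (1).

Suppose $\alpha\in\Phi_0$ and $(\omega_a)_\alpha=(\omega_b)_\alpha=1$. Then $(f_\alpha)_{a,b}\neq0$, so some element of $\cG_{\omega_a,\omega_b}$ has $\deg_\alpha=1$. Write $\lambda$ and $\mu$ as sums of fundamental weights. We can form $\min(\lambda_\alpha,\mu_\alpha)$ disjoint pairs of this kind. Multiply the corresponding elements together, and then multiply by an initial form of degree $0$ having the remaining weights.
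\end{proof}

\subsection{Geometric background}\label{subsec:geometry}

Let $\cR\subset\OO(\widetilde{\Fl}\times\widetilde{\Fl})[\tau^{\pm1}]$ be the Rees algebra, spanned by the $\varphi\tau^{-k}$ with $k\in\Z$ and $\ord\varphi\geq k$. Then $\cR/\tau\cR=\cG$. Moving the third decorated flag to the base point identifies $\cR^U$ with the Rees algebra of $\OO(\cta)$.

I will use a second model of $\cR^U$. Put $\mu^*=-w_0\mu$, and for $F\in\Hom_G(V_\lambda\otimes V_\mu,V_\nu)$ set
\[
f_F=F(v_\lambda\otimes\overline w_0v_\mu)\in V_\nu\subset\OO(\widetilde{\Fl}).
\]
This just fixes the first two decorated flags in opposite position, so it respects products. For $1\leq i\leq r$, let $\deg_if$ be the largest $k$ with $e_i^kf\neq0$. By \cite{PRV}, the map $F\mapsto f_F$ is an isomorphism
\begin{equation}\label{eq:PRV}
\Hom_G(V_\lambda\otimes V_\mu,V_\nu)\cong\{f\in V_\nu\text{ of weight }\lambda-\mu^*:\ \deg_if\leq\mu^*_{\alpha_i}\text{ for }1\leq i\leq r\}.
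\end{equation}
By $\mathfrak{sl}_2$ theory, the right side is zero unless $\lambda$ and $\mu$ are dominant.

Number a weight basis $u_1,\dots,u_\ell$ of $V$ from the \emph{lowest} weight to the highest, and put $s=\lfloor\ell/2\rfloor$. For $1\leq j\leq s$, let $\beta_j$ be the positive root whose root vector is the matrix unit $u_j\mapsto u_{\ell+1-j}$. These strongly orthogonal roots form Kostant's cascade, and the product of their reflections is $w_0$. They give an $\mathfrak{sl}_2$-triple
\[
\mathsf e=\sum_je_{\beta_j},\qquad\mathsf h=\sum_j\beta_j^\vee,\qquad\mathsf f=\sum_jf_{\beta_j},
\]
and the $B$-orbit of $\mathsf f$ is dense in $\g/\fb$ \cite{Kostant}. For $f\in\OO(\widetilde{\Fl})$, let $\deg_0f$ be the total degree of $\exp(\sum_jy_je_{\beta_j})f$ in $y_1,\dots,y_s$.

\begin{lemma}\label{lem:cascade}
For $0\neq F\in\Hom_G(V_\lambda\otimes V_\mu,V_\nu)$ we have $\ord F=\mu(\mathsf h)-\deg_0f_F$.
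\end{lemma}

\begin{proof}
The initial form of $F$ is $G$-equivariant, so it does not vanish on the dense orbit in the tangent bundle of $\Fl$. Hence $\ord F$ is the order in $\tau$ of $F(v_\lambda\otimes\exp(\tau\mathsf f)v_\mu)$. A computation in $\SL_2$ gives $\exp(\tau\mathsf f)v_\mu=\tau^{\mu(\mathsf h)}\exp(\mathsf e/\tau)\overline w_0v_\mu$, up to a non-zero constant. Since $\exp(\mathsf e/\tau)$ fixes $v_\lambda$, we need the order of $\tau^{\mu(\mathsf h)}\exp(\mathsf e/\tau)f_F$. Now $f_F$ is a weight vector and the $\beta_j$ are linearly independent. So no cancellation occurs when every $y_j$ is set equal to $1/\tau$.
\end{proof}

Consequently
\begin{equation}\label{eq:Rees}
\cR^U\cong\bigoplus_{b\in\Z^{r+1}}\{f\in\OO(\widetilde{\Fl}):\ \deg_if\leq b_i\text{ for }0\leq i\leq r\},
\end{equation}
where $F\tau^{-k}$ has $b_0=\mu(\mathsf h)-k$ and $b_i=\mu^*_{\alpha_i}$ for $i\geq1$.

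\subsection{Degenerate flag varieties}\label{subsec:PBW}

Let $A_\lambda\subset\C[\g/\fb]$ be the span of the lowest degree terms of the polynomials $x\mapsto\langle\varphi,\exp(x)v_\lambda\rangle$, where $\varphi\in V_\lambda^*$ and $x\in\fn^-$. It is the dual of the PBW degeneration of $V_\lambda$. The \emph{degenerate flag variety} is $\Fla=\Proj\bigoplus_kA_{k\rho}$. It contains $\g/\fb$ as the locus where the section $1$ of $\OO(1)$ does not vanish. I use the following known results.

\begin{itemize}
\item[(F1)] $A_\lambda=\{f:\deg_\alpha f\leq\lambda_\alpha\text{ for all }\alpha\in\Phi_0\}$, and $A_\lambda A_\mu=A_{\lambda+\mu}$. These are the duals of the presentation theorem and the Cartan component theorem of \cite{FFLA,FFLC}.\footnote{The roots $\varepsilon_i+\varepsilon_j$ of type $C$ impose nothing new. Indeed $f_{\varepsilon_i+\varepsilon_j}$ is a limit of sums of an element of $\Ad_Bf_{2\varepsilon_i}$ and an element of $\Ad_Bf_{2\varepsilon_j}$. So $\deg_{\varepsilon_i+\varepsilon_j}\leq\deg_{2\varepsilon_i}+\deg_{2\varepsilon_j}$.}
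\item[(F2)] $A_{\omega_a}$ is spanned by the minors of $x_{a,a}$. This is the Pl\"ucker realization of the degenerate Grassmannians \cite{FF,FFiL}.
\item[(F3)] $\Fla$ is normal and a local complete intersection \cite{FF,FFiL}. For $\Sp_{2n}$ it has terminal singularities \cite{FFiL}.
\item[(F4)] For $\SL_n$, embed $\g/\fb$ in a product of Grassmannians by the graphs of all the $x_{a,b}$. The closure $R_n$ is a tower of $N$ $\mathbb P^1$-bundles, and it is a resolution of $\Fla$ \cite{FF}.
\end{itemize}

\begin{lemma}\label{lem:Fla}
\begin{enumerate}
\item For each prime divisor $Z$ in the complement of $\g/\fb$ in $\Fla$, there is an $\alpha\in\Phi_0$ with $\ord_Z=-\deg_\alpha$.
\item For $\SL_n$, every positive root occurs in (1), and $R_n\to\Fla$ contracts no divisor.
\item $\Fla$ is Gorenstein and terminal. For $f\in A_{2\rho}$, the form $dx/f$ generates the canonical sheaf wherever $f$ generates $\OO(2)$. Here $dx$ is a translation invariant volume form on $\g/\fb$.
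\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $m_Z>0$ be the order of the section $1$ of $\OO(1)$ along $Z$. For large $k$ we have $A_{k\rho}=H^0(\Fla,\OO(k))$. Comparing with (F1) on the powers of a polynomial $f$ gives
\begin{equation}\label{eq:max}
\max_Z\frac{-\ord_Zf}{m_Z}=\max_{\alpha\in\Phi_0}\frac{\deg_\alpha f}{\rho_\alpha}.
\end{equation}
Fix $Z$. Since $\OO(1)$ is ample, there is an $f$ for which only $Z$ attains the maximum on the left. Let $J$ be the set of roots attaining it on the right. Applying \eqref{eq:max} to $f^kf'$ with $k$ large gives $-\ord_Zf'/m_Z=\max_{\alpha\in J}\deg_\alpha f'/\rho_\alpha$ for every $f'$. A single $\alpha\in J$ must attain this maximum for all $f'$. Otherwise, choose a counterexample for each $\alpha\in J$ and consider their product. So $-\ord_Z$ and $\deg_\alpha$ are proportional. Both have value group $\Z$, so they are equal.

(2) The coordinate function $x_\alpha$ has $\deg_\beta x_\alpha=1$ if $\beta\geq\alpha$ in the root order, and $\deg_\beta x_\alpha=0$ otherwise. So only $\alpha$ attains the maximum in \eqref{eq:max} for $x_\alpha$, and $\alpha$ must occur. This gives $N$ boundary divisors. The variety $R_n$ compactifies affine space and has Picard rank $N$, so it has no others.

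(3) For $\SL_n$, terminality follows from (2), since a Gorenstein variety with a small resolution is terminal. In both types, the Rees construction for vanishing at a point of $\Fl$ gives a flat family over $\mathbb A^1$ with special fiber $\Fla$. Its total space is normal and Gorenstein. The relative canonical bundle agrees with $\OO(-2)$ away from the special fiber. That fiber is a principal prime divisor, so the two bundles agree everywhere. Finally, $dx$ has neither zeros nor poles on $\g/\fb$. It therefore corresponds to a constant multiple of the inverse of the section $1$ of $\OO(2)$.
\end{proof}

\section{The order of vanishing is piecewise linear on the cone}\label{sec:cone}
\subsection{A convexity argument}\label{subsec:convexity}

The argument of this subsection will be used twice, so I give it in general form. Let $Q$ be a smooth variety over $\Q$ with a nowhere vanishing volume form $\omega$. Suppose $Q$ contains a dense open split torus with character lattice $L$. On this torus $\omega$ is a constant times $z^g\,d\log z$ for some $g\in L$, where $d\log z$ is the invariant volume form. Fix a total order on $L$ compatible with addition, and let $\bv(f)$ be the largest exponent of $f\in\OO(Q)$.

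Let $Z_1,\dots,Z_l$ be geometrically irreducible divisors on smooth varieties birational to $Q$. Say $\omega$ has a pole of order $k_j$ along $Z_j$. In $M=L\oplus\Z^l$, set
\[
S=\{(\bv(f),b):\ 0\neq f\in\OO(Q),\ \ord_{Z_j}f\geq-b_j\text{ for all }j\},\qquad\kappa=(g,k_1,\dots,k_l).
\]
The semigroup $S$ is unchanged by extending scalars to $\C$. Let $C$ be the closed convex cone it spans.

\begin{prop}\label{prop:convex}
Suppose $S$ generates $M$ as a group.
\begin{enumerate}
\item $M\cap\Int C\subset\kappa+S$.
\item If $\kappa\in\Int C$, then $S=M\cap C$. Furthermore, $C$ is cut out by finitely many inequalities $\phi\geq0$, with $\phi$ integral and $\phi(\kappa)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $m=(m',c)\in M\cap\Int C$. Write $m=\sum_ir_is_i$ with all $r_i>0$, where the $s_i$ are finitely many elements of $S$ that generate $M$. Choose $f_i\in\OO(Q)$ realizing $s_i$. As the prime $p$ varies, the lattice vector $pm-\kappa-\sum\lfloor pr_i\rfloor s_i$ stays bounded. So for large $p$ we can write $pm-\kappa=\sum n_is_i$ with integers $n_i=pr_i+O(1)\geq0$. The form $\eta=\prod f_i^{n_i}\cdot\omega$ is regular on $Q$. It has a pole of order at most $pc_j$ along $Z_j$, and the largest exponent of $\eta/d\log z$ is $pm'$.

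Now reduce modulo $p$. For large $p$, the variety $Q$ and fixed charts along the $Z_j$ remain smooth, and the leading coefficients of the $f_i$ remain non-zero. The Cartier operator $\mathcal C$ on top degree forms preserves regularity on smooth varieties, and it satisfies $\mathcal C(f^p\eta)=f\,\mathcal C(\eta)$. It sends $z^{pu}d\log z$ to $z^ud\log z$ and kills all other monomials \cite[Section~1.3]{BrionKumar}. So $\mathcal C(\eta)$ is regular on $Q$, has a pole of order at most $c_j$ along $Z_j$, and has largest exponent $m'$. Since $n_i=O(p)$, its exponents lie in a finite set $\Sigma$ that does not depend on $p$.

Among forms with exponents in $\Sigma$, regularity on $Q$ and the bounds $c_j$ define the kernel of a fixed integer matrix. This holds over $\Q$ and, by generic freeness, modulo every large prime. Row reduction of a fixed matrix commutes with reduction modulo large primes. So there is a form over $\Q$ with the same bounds and with largest exponent $m'$. Dividing it by $\omega$ shows that $m-\kappa\in S$.

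(2) If $m\in M\cap C$, then $m+\kappa\in\Int C$, and so $m\in S$ by (1).

The cone $C$ is the intersection of its supporting half-spaces at those boundary points where the supporting hyperplane is unique \cite[Theorem~18.8]{Rockafellar}. Let $x$ be such a point, with half-space $\phi\geq0$, and normalize so that $\phi(\kappa)=1$. Suppose $\phi$ is not integral. Then some $m\in M$ has $0<\phi(m)<1$. By uniqueness of the supporting hyperplane, $m+t_0x\in\Int C$ for some $t_0>0$. So there is a $\delta>0$ such that, for all $t\geq t_0$, the $\delta$-ball about $m+tx$ lies in $\Int C\cap\{\phi<1\}$. By Dirichlet's approximation theorem, one of these balls contains a lattice point $m_1$. Then (1) gives $m_1-\kappa\in C$, although $\phi(m_1-\kappa)<0$.

Hence $\phi$ is integral. Since $\kappa$ is interior, the forms that are non-negative on $C$ and equal to $1$ at $\kappa$ make up a bounded set. Only finitely many of them are integral.
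\end{proof}

\subsection{The reduced word}\label{subsec:word}

Let $(i_1,\dots,i_N)$ be a reduced word for $w_0$. For $0\neq f\in V_\nu$, the highest weight component of
\[
\exp(t_Ne_{i_N})\cdots\exp(t_1e_{i_1})f
\]
is a non-zero polynomial in $t$. Let $\str f\in\Z^N$ be its lexicographically largest exponent. Then $\str(ff')=\str f+\str f'$. To compute $\str f$, apply $e_{i_1}$ as many times as possible without reaching $0$, then $e_{i_2}$, and so on. If this ends at a highest weight vector, then $\str f$ is the list of exponents used.

Let $E_j$ be the matrix unit $u_j\mapsto u_{j+1}$. I think of it as sitting in the \emph{gap} between positions $j$ and $j+1$. For $\SL_n$ the simple root vectors are the $E_j$. For $\Sp_{2n}$, with a suitable symplectic form, they are $E_n$ and the $E_j+E_{2n-j}$ with $j<n$. Either way, each gap belongs to one simple root vector.

For $1\leq c\leq\ell$, let
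\[
W_c=\{\lfloor(\ell-c)/2\rfloor+1,\ \dots,\ \lfloor(\ell-c)/2\rfloor+c\}.
\]
These intervals grow from the middle, alternately to the left and to the right. Our word is a concatenation of blocks, indexed by $k=2,3,\dots,\ell$ for $\SL_n$ and by $k=2,4,\dots,\ell$ for $\Sp_{2n}$. Block $k$ lists the $k-1$ gaps inside $W_k$ in order, starting from the end $W_k\setminus W_{k-1}$. For $\Sp_{2n}$ this is always the right end. The blocks are the longest minimal coset representatives for a chain of parabolic subgroups of the Weyl group, so they form a reduced word for $w_0$.

For $1\leq c<k$, let $\one_{k,c}\in\Z^N$ have entry $1$ in the first $c$ places of block $k$, and $0$ elsewhere. These vectors form a basis of $\Z^N$. Their sum $\sigma$ has entries $(k-1,k-2,\dots,1)$ in block $k$.

\begin{prop}\label{prop:strings}
\begin{enumerate}
\item Each $\one_{k,c}$ is the string of a vector in a fundamental representation.
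\item The lowest weight vector of $V_\rho$ has string $\sigma$.
\item There is a $\zeta\in V_{2\rho}$ with $\str\zeta=\sigma$, $\deg_0\zeta\leq s$, and $\deg_i\zeta\leq2$ for $1\leq i\leq r$.
\end{enumerate}
\end{prop}

\begin{proof}
For a non-empty proper subset $I\subset\{1,\dots,\ell\}$, let $\Delta_I$ be the projection of $u_I=\bigwedge_{i\in I}u_i$ to the highest component of $\bigwedge^{|I|}V$. For $\Sp_{2n}$ this component is $V_{\omega_a}$ with $a=\min(|I|,2n-|I|)$. We can compute $\str\Delta_I$ on $u_I$ itself.

Regard $I$ as a word in $0$ and $1$. Then $E_j$ turns $10$ into $01$ at gap $j$, and it kills $u_I$ if there is no such descent at that gap. The highest weight vector is the sorted word $0\cdots01\cdots1$. If the word is already sorted on $W_k$, block $k$ contributes $0$.

Suppose instead that block $k$ starts at the right, and that the word on $W_k$ is $0^{k-1-c}1^c0$. The block moves the final $0$ to the left past the $c$ ones. It contributes $\one_{k,c}$ and leaves $W_k$ sorted. There is never more than one descent in $W_k$, so this is correct for $\Sp_{2n}$ as well. Symmetrically, if the block starts at the left, the word $10^c1^{k-1-c}$ contributes $\one_{k,c}$.

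(1) Put the appropriate one of these two words on $W_k$, with zeros to its left and ones to its right. No other block contributes.

(2) Each step reflects an extremal weight. For $\SL_n$, the weight $-\rho$ has coordinates $(n,\dots,1)$. In block $k$ the new coordinate passes the $k-1$ sorted ones, and the differences are $k-1,\dots,1$. For $\Sp_{2n}$, the coordinates on $W_{2l}$ just before block $2l$ are
\[
(l,\ -(l-1),\dots,-1,\ 1,\dots,l-1,\ -l).
\]
The exponents are $2l-1,\dots,l+1$, then $l$ at the middle gap, and then $l-1,\dots,1$.

(3) Write $W_c'$ for the complement of $W_c$, and set
\[
\zeta=\prod_{c=1}^{n-1}\Delta_{W_c}\Delta_{W'_c}\quad\text{for }\SL_n,\qquad\qquad
\zeta=\Delta_{\{n+1,\dots,2n\}}\prod_{c=1}^{2n-1}\Delta_{W_c}\quad\text{for }\Sp_{2n}.
\]
Each fundamental weight occurs twice, so $\zeta\in V_{2\rho}$. The factor $\Delta_{\{n+1,\dots,2n\}}$ is a highest weight vector and affects none of the remaining claims.

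By the rule above, $\str\Delta_{W_c}$ is the sum of $\one_{k,c}$ over the blocks $k>c$ that start at the right. For $\SL_n$, $\str\Delta_{W_c'}$ is the sum over the blocks $k>c$ that start at the left. Hence $\str\zeta=\sigma$.

For $i\geq1$, $\deg_i\Delta_I$ is at most the number of descents of $I$ at gaps belonging to $e_i$. The only descent of $W_c$ is at gap $\lfloor(\ell+c)/2\rfloor$. The only possible descent of $W'_c$ is at gap $\lfloor(\ell-c)/2\rfloor$. In all, each gap occurs at most twice, and for $\Sp_{2n}$ only gaps $j\geq n$ occur. So $\deg_i\zeta\leq2$.

Finally, $\deg_0\Delta_I$ is at most the number of $j\leq s$ with $j\in I$ and $\ell+1-j\notin I$. This number is $1$ for $I=W_c$ with $\ell-c$ odd, and it is $0$ for all the other factors. There are $s$ such values of $c$.
\end{proof}

\subsection{The cone \texorpdfstring{$\Xi$}{Xi} and the function \texorpdfstring{$d$}{d}}

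\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Apply Section~\ref{subsec:convexity} to $Q=\widetilde{\Fl}$, with its $G$-invariant volume form $\omega$. Use the torus
\[
(t,h)\mapsto\exp(-t_1e_{i_1})\cdots\exp(-t_Ne_{i_N})\,\overline w_0hU.
\]
Its character lattice is $\Lambda\oplus\Z^N$, where $\Lambda$ is the weight lattice. Index and order it so that $\bv(f)=(\nu,\str f)$ for $f\in V_\nu$. The $\Lambda$-component of the exponent $g$ of $\omega$ is $2\rho$.

Each $\deg_i$ is the degree along a vector subgroup $U_i\subset U$. This subgroup has dimension $1$ for $i\geq1$ and dimension $s$ for $i=0$. The big cell is equivariantly a product $U_i\times Q_i$, and on it $\omega$ is the product of an invariant form on $U_i$ with a form on $Q_i$. So $\deg_i$ is the order of pole along the hyperplane at infinity of $U_i$. Along this divisor $\omega$ has a pole of order $\dim U_i+1$.

By \eqref{eq:Rees}, the semigroup $S\subset M=\Lambda\oplus\Z^N\oplus\Z^{r+1}$ is then the value semigroup of $\cR^U$. It contains the basis vectors $\be_0,\dots,\be_r$ of $\Z^{r+1}$ and the vectors $(\omega_a,0,0)$. With Proposition~\ref{prop:strings}(1), this shows that $S$ generates $M$.

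I claim that $\kappa'=(2\rho,\sigma,(s+1,2,\dots,2))$ lies in $\Int C$. Let $\phi$ be a linear form with $\phi\geq0$ on $S$ and $\phi(\kappa')=0$. The element $\zeta$ shows that $\kappa'-\be_0\in S$, so $\phi(\be_0)=0$. The lowest weight vector of $V_\rho$ gives the element $m_-=(\rho,\sigma,(\rho(\mathsf h),1,\dots,1))$ of $S$, and
\[
\kappa'=m_-+\sum_{a=1}^r(\omega_a,0,0)+\sum_{i=1}^r\be_i+(s+1-\rho(\mathsf h))\,\be_0.
\]
Therefore $\phi$ vanishes on every $(\omega_a,0,0)$ and every $\be_i$. So it depends only on the string coordinates. It is non-negative on each $\one_{k,c}$ and zero on their sum, so $\phi=0$. This proves the claim.

Proposition~\ref{prop:convex}(1) now gives $\kappa'-\kappa\in S$. This vector has $\Lambda$-component $0$ and $\Z^{r+1}$-component $0$, so it is the value of a constant. Thus $\kappa=\kappa'\in\Int C$, and Proposition~\ref{prop:convex}(2) applies. Since $\be_0$ and $\kappa-\be_0$ lie in $S$, each of the resulting inequalities has $\phi(\be_0)\in\{0,1\}$.

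Make the unimodular change of coordinates from $(\nu,a,b)$ to $(p,k)$, where $p=(\nu,a,\mu)$ and $\mu,k$ are as in \eqref{eq:Rees}. The remaining weight is $\lambda=\nu+\mu^*-\sum_ja_j\alpha_{i_j}$. The vector $\be_0$ becomes $(0,-1)$. So the inequalities with $\phi(\be_0)=0$ define a cone $\Xi$ in the $p$ coordinates. Each of the others bounds $k$ from above by an integral linear form in $p$. There is at least one of these, because $b_0\geq0$ on $S$. Let $d$ be their minimum. Then
\[
S=\{(p,k)\in\Xi(\Z)\times\Z:\ k\leq d(p)\}.
\]

For each $p\in\Xi(\Z)$, choose a homogeneous $F_p$ such that $F_p\tau^{-d(p)}$ has value $(p,d(p))$. The $F_p$ with $d(p)\geq k$ lie in $\{\ord\geq k\}$. They have distinct leading exponents, and they exhaust the leading exponents of that space. So they form a basis of it, which proves (2) and (3).

Finally, $S$ is finitely generated and the pieces of $\cR^U$ of fixed degree $(\nu,b)$ are finite dimensional. So $\cR^U$ is finitely generated, and it degenerates flatly to $\C[S]$ by the usual construction \cite{Anderson}.
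\end{proof}

\begin{cor}\label{cor:CM}
The algebra $\cR$ is finitely generated and has rational singularities. In particular it is normal and Cohen-Macaulay.
\end{cor}

\begin{proof}
The normal toric algebra $\C[S]$ has rational singularities. By Elkik's theorem \cite{Elkik}, so does the positively graded algebra $\cR^U$. Finite generation and rational singularities pass from $\cR^U$ to $\cR$ by Popov's theorem \cite{Popov}.
\end{proof}

\section{From the cone to the defining relations}\label{sec:relations}
\subsection{The volume form on the special fiber}

Let $X=\Spec\cR$, and let $E=\Spec\cG$ be the prime divisor $\tau=0$. The group $G\times H\times H$ acts on both. Write a generic pair of decorated flags as
\[
(u\exp(\tau x)h_1U,\ uh_2U),\qquad u\in U^-,\quad x\in\fn^-,\quad h_1,h_2\in H.
\]
This embeds $\cR$ birationally in $\OO(U^-\times\fn^-\times H\times H)[\tau]$. Modulo $\tau$, it sends $f\in\cG_{\lambda,\mu}$ to $h_1^\lambda h_2^\mu f(u,x)$, and this map is injective on $\cG$. So the two rings have the same discrete valuation ring at $(\tau)$. In particular $\C(E)=\C(u,x,h_1,h_2)$. We regard $\cM_{\lambda,\mu}$ as a $G$-stable subspace of $\C(E)$ by the same rule $f\mapsto h_1^\lambda h_2^\mu f(u,x)$.

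Consider the form $\tau^{-N}\omega_1\wedge\omega_2\wedge d\tau$ on $X$, where $\omega_1$ and $\omega_2$ here denote the invariant volume forms on the two copies of $\widetilde{\Fl}$. It has no zeros or poles away from $E$, since the boundary of $\widetilde{\Fl}$ in its affine closure has codimension at least $2$. In our coordinates it is $\pm\Omega\wedge d\tau$, where
\begin{equation}\label{eq:Omega}
\Omega=h_1^{2\rho}h_2^{2\rho}\ du\wedge dx\wedge d\log h_1\wedge d\log h_2.
\end{equation}
So it has order $0$ along $E$ as well. By Corollary~\ref{cor:CM}, $X$ is Gorenstein. By adjunction, \emph{$E$ is Gorenstein and $\Omega$ generates its dualizing sheaf.} We do not yet know that $E$ is normal.

\subsection{Invariant divisors}

\begin{prop}\label{prop:divisors}
Let $E^\sharp\to E$ be a proper, birational, $G\times H\times H$-equivariant morphism with $E^\sharp$ normal. Let $D\subset E^\sharp$ be an invariant prime divisor. Then $\ord_D\Omega\geq0$. If $\ord_D\Omega=0$, then $\ord_D\geq0$ on every $\cM_{\lambda,\mu}$.
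\end{prop}

\begin{proof}
Let $w$ be the restriction of $\ord_D$ to $\C(u,x)$. Since $\ord_D$ is $H\times H$-invariant, there is an integral linear form $\xi$ with
\begin{equation}\label{eq:monomial}
\ord_D\Big(\sum h_1^\lambda h_2^\mu f_{\lambda,\mu}\Big)=\min\big(\xi(\lambda,\mu)+w(f_{\lambda,\mu})\big).
\end{equation}
We know that $\ord_D\geq0$ on $\cG$. For dominant $\lambda$ and $\mu$, the space $\cG_{\lambda,\mu}$ contains an element with $f(u,x)=1$. So $\xi(\lambda,\mu)\geq0$ for dominant weights.

Suppose first that $w$ is trivial. Then $\xi\neq0$, and $D$ is the toric divisor of $H\times H$ over $\C(u,x)$ defined by $\xi$. By \eqref{eq:Omega}, $1+\ord_D\Omega=\xi(2\rho,2\rho)\geq2$, and there is nothing more to prove.

Otherwise $w$ is divisorial, being the restriction of a divisorial valuation to a subfield. So $w=c\ord_Z$ for a positive integer $c$ and a prime divisor $Z$ on a model of $\C(u,x)$. By $G$-invariance, $w$ is trivial on $\C(u)=\C(\Fl)$. Therefore $Z$ has a center on $Y=U^-\times\Fla$.

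By Lemma~\ref{lem:minors}(1), (F1) and (F2), the polynomials $f(1,\cdot)$ with $f\in\cG_{2\rho,2\rho}$ span $A_{2\rho}$. By $G$-stability, the same is true of the $f(u,\cdot)$ for every $u$. So we can choose $f_0\in\cG_{2\rho,2\rho}$ that generates $\OO(2)$ at the generic point of the center of $Z$. By Lemma~\ref{lem:Fla}(3), the form $\eta=du\wedge dx/f_0$ generates the canonical sheaf of $Y$ there. Since $Y$ is terminal, $\ord_Z\eta\geq0$, with equality only if $Z$ is a divisor on $Y$ itself.

Now $\Omega=(h_1^{2\rho}h_2^{2\rho}f_0)\cdot\eta\wedge d\log h_1\wedge d\log h_2$. By \eqref{eq:monomial}, $\ord_D$ is a monomial valuation in $h_1$, $h_2$ and a local equation of $Z$. Hence
\[
1+\ord_D\Omega=\ord_D\big(h_1^{2\rho}h_2^{2\rho}f_0\big)+c\,(1+\ord_Z\eta)\geq1.
\]
This is the first claim. If equality holds, then $c=1$ and $Z$ is a divisor on $Y$. There are two cases.

If $Z$ meets $U^-\times\g/\fb$, then every $f\in\cM_{\lambda,\mu}$ is regular along $Z$. So $\ord_D(h_1^\lambda h_2^\mu f)\geq\xi(\lambda,\mu)\geq0$.

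If not, then $w=-\deg_\alpha$ for some $\alpha\in\Phi_0$, by Lemma~\ref{lem:Fla}(1). Applying $\ord_D\geq0$ to the element of Lemma~\ref{lem:minors}(2) gives $\xi(\lambda,\mu)\geq\min(\lambda_\alpha,\mu_\alpha)$. So for $f\in\cM_{\lambda,\mu}$ we get $\ord_D(h_1^\lambda h_2^\mu f)=\xi(\lambda,\mu)-\deg_\alpha f\geq0$.
\end{proof}

\begin{cor}\label{cor:normal}
$E$ is normal and has rational singularities.
\end{cor}

\begin{proof}
Let $E^\sharp$ be the normalization of $E$, with conductor ideal $\mathfrak c$. By duality, the canonical module of $E^\sharp$ is $\mathfrak c\,\Omega$. So the polar divisor of $\Omega$ on $E^\sharp$ is cut out by $\mathfrak c$, and it is invariant. By Proposition~\ref{prop:divisors} it is empty. Thus $1\in\mathfrak c$, and $E$ is normal.

Applying the proposition to an equivariant resolution shows that $E$ has canonical singularities. Canonical singularities are rational \cite[Theorem~5.22]{KM}.
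\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
The space $\cM_{\lambda,\mu}\subset\C(E)$ is a union of finite dimensional $G\times H\times H$-modules. The poles of any one of these modules form an invariant divisor on $E$. The group is connected, so each component $D$ is invariant. Since $\Omega$ generates the canonical sheaf, $\ord_D\Omega=0$. Proposition~\ref{prop:divisors} then says that there is no pole along $D$. As $E$ is normal, $\cM_{\lambda,\mu}\subset\cG$. Comparing $H\times H$-weights gives
\begin{equation}\label{eq:equal}
\cG_{\lambda,\mu}=\cM_{\lambda,\mu},
\end{equation}
and Lemma~\ref{lem:reduction} finishes the proof.
\end{proof}

\section{Recovering the graded character from two polytopes}\label{sec:formula}

From now on $G=\SL_n$. Put $A_{\lambda,\mu}=A_\lambda\cap A_\mu$. By \eqref{eq:equal} and (F1), $\cG_{\lambda,\mu}=H^0(\Fl,\mathcal E_{\lambda,\mu})$, where $\mathcal E_{\lambda,\mu}$ is the homogeneous vector bundle with fiber $A_{\lambda,\mu}\otimes\C_{-\lambda-\mu}$. I will compute the character of this fiber and show that the bundle has no higher cohomology.

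\subsection{A basis for the fiber}

By \cite{FFLA}, there is a total order on $\Z^{\Phi^+}$, compatible with addition, for which $P(\lambda)$ is the set of leading exponents of $A_\lambda$ for every $\lambda$. The points of $P(\omega_a)$ are antichains, that is, strictly nested families of pairs. Exactly one term of a minor of $x_{a,b}$ is an antichain, so that term is the leading one. Every antichain arises in this way. By Lemmas~\ref{lem:reduction} and~\ref{lem:minors}, a minor of $x_{a,b}$ has
\begin{equation}\label{eq:minordeg}
\deg_{(i,j)}\leq1\ \text{ if }i\leq a\leq b<j,\qquad\deg_{(i,j)}=0\ \text{ otherwise}.
\end{equation}
In the first case, some entry of $x_{a,b}$ attains the bound.

\begin{prop}\label{prop:fiber}
For each $m\in\Z_{\geq0}^{\Phi^+}$ there is a polynomial $f_m$ with leading exponent $m$ and with $\deg_\alpha f_m\leq L_\alpha(m)$ for all $\alpha$. The $f_m$ with $m\in P(\lambda)\cap P(\mu)$ form a basis of $A_{\lambda,\mu}$.
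\end{prop}

\begin{proof}
Apply Section~\ref{subsec:convexity} to $Q=\g/\fb$ with $\omega=dx$, the coordinate torus, and the $N$ boundary divisors of $\Fla$. By Lemma~\ref{lem:Fla}, $\kappa=(\one,(2\rho_\alpha)_\alpha)$, where $\one$ has all entries $1$. The constants and the coordinate functions show that $S$ generates $M$.

The antichains $\{(a-k,b+1+k):k\geq0\}$ with $b\in\{a,a+1\}$ partition $\Phi^+$. The product of the corresponding minors has leading exponent $\one$. By \eqref{eq:minordeg}, it has $\deg_\alpha\leq2\rho_\alpha-1$ for all $\alpha$. So $\kappa-\sum_\alpha\be_\alpha\in S$. A form that is non-negative on $S$ and zero at $\kappa$ therefore kills every $\be_\alpha$. It is then non-negative on $\Z_{\geq0}^{\Phi^+}$ and zero at $\one$, so it vanishes. Thus $\kappa\in\Int C$.

Each inequality given by Proposition~\ref{prop:convex} satisfies $\sum_\alpha\phi(\be_\alpha)\leq\phi(\kappa)=1$. So it involves at most one of the bounds $b_\alpha$. It is therefore enough to meet the bounds $L_\alpha(m)$ one root at a time. Fix $\alpha=(i,j)$, and view $m$ as a multiset. By Mirsky's theorem, the part of $m$ lying within $[i,j]$ is a sum of $L_\alpha(m)$ antichains. Multiply the corresponding minors by the coordinate functions of the remaining pairs, which have $\deg_\alpha=0$. This gives the required polynomial.

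For the last claim, $f_m\in A_{\lambda,\mu}$ for $m\in P(\lambda)\cap P(\mu)$, by (F1). Conversely, every leading exponent of $A_{\lambda,\mu}$ lies in $P(\lambda)\cap P(\mu)$.
\end{proof}

So the algebra $\mathcal A=\bigoplus_{\lambda,\mu}A_{\lambda,\mu}$ degenerates to a normal toric algebra. As in Corollary~\ref{cor:CM}, it is finitely generated and has rational singularities.

\subsection{Vanishing of higher cohomology}

\begin{lemma}\label{lem:integral}
$\mathcal A$ is integral over the image of the restriction map $\cG\to\mathcal A$, $f\mapsto f(1,\cdot)$.
\end{lemma}

\begin{proof}
Take $m\in P(\lambda)\cap P(\mu)$. Write $L_{ij}=L_{(i,j)}(m)$, with $L_{ij}=0$ for $j\leq i$. For $i<j$, I claim that
\[
c_{ij}=L_{ij}+L_{i+1,j-1}-L_{i,j-1}-L_{i+1,j}\geq0.
\]
This is immediate for $j\leq i+2$. Otherwise, $L_{i,j-1}$ is attained on a lattice path from $(i,i+1)$ to $(j-2,j-1)$, and $L_{i+1,j}$ on a lattice path from $(i+1,i+2)$ to $(j-1,j)$. These paths meet, and exchanging their tails proves the claim.

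Form the multiset containing $c_{kl}$ copies of the interval $\{k,\dots,l-1\}$. By telescoping, exactly $L_{ij}$ of its members lie in $\{i,\dots,j-1\}$. Since $L_{ij}\leq\lambda_{(i,j)}$, Hall's marriage theorem lets us choose a point $a_I$ in each member $I$ so that $\lambda-\sum_I\omega_{a_I}$ is dominant. In the same way, choose $b_I\in I$ so that $\mu-\sum_I\omega_{b_I}$ is dominant.

Let $\Pi$ be the set of products over $I$ of one minor of $x_{a_I,b_I}$, where the two indices are put in increasing order. By Lemma~\ref{lem:minors}(1), $\Pi$ lies in the image of $\cG_{\lambda,\mu}$. By (F4), $\Pi$ generates a line bundle on $R_n$. By Lemma~\ref{lem:Fla}(2) and \eqref{eq:minordeg}, the sections of this bundle are the polynomials $f$ with
\[
\deg_{(i,j)}f\leq\#\{I:\ i\leq a_I<j\text{ and }i\leq b_I<j\}\qquad\text{for all }i<j.
\]
The right side is at least $L_{ij}$, so $f_m$ is a section. On a projective variety, every section of a line bundle is integral over the graded algebra generated by a base point free set of sections. So $f_m\in A_{\lambda,\mu}$ is integral over the algebra generated by $\Pi\subset A_{\lambda,\mu}$.
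\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Let $E'$ be the relative spectrum of $\bigoplus_{\lambda,\mu}\mathcal E_{\lambda,\mu}$ over $\Fl$. It is a locally trivial bundle with fiber $\Spec\mathcal A$, so it has rational singularities. Its ring of functions is $\cG$, and its function field is $\C(u,x,h_1,h_2)$. So there is a birational morphism $E'\to E$.

By Lemma~\ref{lem:integral} and $G$-equivariance, $E'\to\Fl\times E$ is finite. Hence $E'\to E$ is proper. The affine variety $E$ also has rational singularities, by Corollary~\ref{cor:normal}. So $H^i(E',\OO)=0$ for $i>0$. That is, every $\mathcal E_{\lambda,\mu}$ has vanishing higher cohomology.

The graded character of $\cG_{\lambda,\mu}$ is therefore an Euler characteristic. By Proposition~\ref{prop:fiber}, the degree $k$ part of $\mathcal E_{\lambda,\mu}$ is filtered by line bundles of weight $\lambda+\mu-\wt m$, one for each $m\in P(\lambda)\cap P(\mu)$ with $|m|=k$. By the Borel-Weil-Bott theorem, the Euler characteristic of such a line bundle is dual to $\chi_{\lambda+\mu-\wt m}$. Since $\cG_{\lambda,\mu}=(V_\lambda*V_\mu)^*$, the formula follows.
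\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} D.~Anderson, \emph{Okounkov bodies and toric degenerations}, Math. Ann. 356 (2013).

\bibitem{BK} L.~Barth and D.~Kus, \emph{Graded decompositions of fusion products in rank two}, Kyoto J. Math. 62 (2022).

\bibitem{BZ} A.~Berenstein and A.~Zelevinsky, \emph{Tensor product multiplicities, canonical bases and totally positive varieties}, Invent. Math. 143 (2001).

\bibitem{BrionKumar} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem{CFS} V.~Chari, G.~Fourier and D.~Sagaki, \emph{Posets, tensor products and Schur positivity}, Algebra Number Theory 8 (2014).

\bibitem{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel and G.~Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.

\bibitem{DP} G.~Dobrovolska and P.~Pylyavskyy, \emph{On products of $\mathfrak{sl}_n$ characters and support containment}, J. Algebra 316 (2007).

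\bibitem{Elkik} R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. 47 (1978).

\bibitem{FeiTensor} J.~Fei, \emph{Tensor product multiplicities via upper cluster algebras}, arXiv:1603.02521.

\bibitem{FeiBlocks} J.~Fei, \emph{Three-point conformal blocks in type $A$ via theta bases and Laurent phenomenon algebras}, arXiv:2612.05264.

\bibitem{FL} B.~Feigin and S.~Loktev, \emph{On generalized Kostka polynomials and the quantum Verlinde rule}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).

\bibitem{FF} E.~Feigin and M.~Finkelberg, \emph{Degenerate flag varieties of type A: Frobenius splitting and BW theorem}, Math. Z. 275 (2013).

\bibitem{FFiL} E.~Feigin, M.~Finkelberg and P.~Littelmann, \emph{Symplectic degenerate flag varieties}, Canad. J. Math. 66 (2014).

\bibitem{FFLA} E.~Feigin, G.~Fourier and P.~Littelmann, \emph{PBW filtration and bases for irreducible modules in type $A_n$}, Transform. Groups 16 (2011).

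\bibitem{FFLC} E.~Feigin, G.~Fourier and P.~Littelmann, \emph{PBW filtration and bases for symplectic Lie algebras}, Int. Math. Res. Not. (2011).

\bibitem{Fourier} G.~Fourier, \emph{New homogeneous ideals for current algebras: filtrations, fusion products and Pieri rules}, Mosc. Math. J. 15 (2015).

\bibitem{Francone} L.~Francone, \emph{The minimal monomial lifting of cluster algebras I: branching problems}, arXiv:2310.11808.

\bibitem{Knutson} A.~Knutson, \emph{Frobenius splitting, point-counting, and degeneration}, arXiv:0911.4941.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Kostant} B.~Kostant, \emph{The cascade of orthogonal roots and the coadjoint structure of the nilradical of a Borel subgroup of a semisimple Lie group}, Mosc. Math. J. 12 (2012).

\bibitem{Kumar} S.~Kumar, \emph{Proof of Wahl's conjecture on surjectivity of the Gaussian map for flag varieties}, Amer. J. Math. 114 (1992).

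\bibitem{LMP} V.~Lakshmibai, V.~B.~Mehta and A.~J.~Parameswaran, \emph{Frobenius splittings and blow-ups}, J. Algebra 208 (1998).

\bibitem{LT} N.~Lauritzen and J.~F.~Thomsen, \emph{Maximal compatible splitting and diagonals of Kempf varieties}, Ann. Inst. Fourier 61 (2011).

\bibitem{Magee} T.~Magee, \emph{Littlewood-Richardson coefficients via mirror symmetry for cluster varieties}, Proc. Lond. Math. Soc. 121 (2020).

\bibitem{PRV} K.~R.~Parthasarathy, R.~Ranga Rao and V.~S.~Varadarajan, \emph{Representations of complex semi-simple Lie groups and Lie algebras}, Ann. of Math. 85 (1967).

\bibitem{Popov} V.~L.~Popov, \emph{Contraction of the actions of reductive algebraic groups}, Math. USSR-Sb. 58 (1987).

\bibitem{Rockafellar} R.~T.~Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{Speyer} D.~Speyer, \emph{L-log-concavity and a proof of the conjecture of Lam, Postnikov and Pylyavskyy}, arXiv:2601.05007.

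\bibitem{Thomsen} J.~F.~Thomsen, \emph{A proof of Wahl's conjecture in the symplectic case}, Transform. Groups 18 (2013).

\end{thebibliography}

\end{document}
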